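\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Wt}{Wt}
\DeclareMathOperator{\ori}{or}
\DeclareMathOperator{\Berg}{Berg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator*{\Res}{Res}

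\title{A residue formula for holomorphic anomalies at all loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the quantum master equation of a translation invariant holomorphic field theory on $\CC^d$, in every dimension and to all orders in $\hbar$.
After a universal finite renormalization, each Feynman graph contributes an average, over the orderings of its edges, of a product of $d$ iterated one-variable residues.
In particular, all coefficients are explicit rational numbers.
We also prove that, up to finite renormalization, the quadratic identities among holomorphic Feynman integrals determine every loop order from the first.
Both results extend to topological-holomorphic theories on $\CC^d\times\RR$, where two loops take the place of one.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A field theory that depends only on a complex structure ought to be governed by algebra.
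The first question to ask of such a theory is whether it can be quantized, and in the Batalin--Vilkovisky formalism this means solving the quantum master equation (QME).
In complex dimension one the answer is indeed algebraic.
Li \cite{Li} proved that, to all orders in $\hbar$, the QME of a chiral theory is expressed by the residue of the operator product of the interaction with itself.
Wick's theorem evaluates this residue, and no integrals are left to do.

Williams \cite{Wil} set up holomorphic field theory in any dimension.
He proved that theories on $\CC^d$ are finite at one loop and that the one-loop anomaly is carried by wheels with $d+1$ vertices, and he left higher loops as an open problem.
The analytic half of that problem has since been solved.
Wang \cite{Wang} proved finiteness at all loops on $\CC^d$, Wang and Williams \cite{WW} did so on $\CC^d\times\RR^k$, and Wang and Yan \cite{WY} treated K\"ahler manifolds.
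For $k\geq2$ there are no anomalies \cite{WW,BG}.
For $k=0,1$ the anomaly is a sum of universal integrals indexed by \emph{Laman graphs}.
These integrals were introduced by Budzik, Gaiotto, Kulp, Wu and Yu \cite{BGKWY} and by Gaiotto, Kulp and Wu \cite{GKW}.

The other half of the problem is to say what the anomaly is.
The integrals are taken over curved semialgebraic regions, and the all-loop evaluations that we know of past dimension one concern special families of graphs with $d=2$.
Gui, Wang and Williams \cite{GWW} give a recursion for graphs built by successively attaching triangles.
Li, Liu and Chang \cite{LLC} evaluate families that can be reduced by series, parallel and star-triangle moves, which suffice for the supercharge of four-dimensional gauge theories.
Closest in spirit to the present paper is the work of Felder, Gui and Young \cite{FGY}, who construct a homotopy chiral algebra on affine $d$-space by purely algebraic means.

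We prove two results.
The main one, Theorem \ref{thm:main}, extends Li's theorem to every dimension.
It says that after a universal finite renormalization the QME on $\CC^d$ reads
\[
Q^{hol}I+\sum_{\Gamma\ \mathrm{Laman}}\frac{\hbar^{\ell(\Gamma)}}{|\Aut\Gamma|\;|E(\Gamma)|!}\sum_{<}\pm\,(\rho_{\tau_1}\otimes\cdots\otimes\rho_{\tau_d})(I,\ldots,I)=0 .
\]
Here $\ell$ is the number of loops and $<$ runs over the orderings of the edges.
An explicit combinatorial rule attaches to each ordering $d$ ways $\tau_1,\ldots,\tau_d$ of merging the vertices two at a time, one for each complex coordinate.
The factor $\rho_\tau$ is the iterated residue that the graph would contribute, in a free vertex algebra, to operator products taken in the order $\tau$.
On $\CC^d\times\RR$ there is one more factor, a product of coefficients of the Moyal bracket.

The second result concerns the quadratic identities that the integrals satisfy.
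It was observed in \cite{BGKWY} that these identities appear to determine all the integrals from the one-loop triangle.
We prove this in every dimension, up to finite renormalization (Corollary \ref{cor:rigid}).
The reason is that, from two loops on, the complex controlling the identities has the same cohomology as Kontsevich's graph complex for $\RR^k$.
The holomorphic directions drop out of it entirely (Theorem \ref{thm:cohomology}).

The idea behind the formula is the following.
The integrand of a graph is a product of differential forms on the space of Schwinger parameters, one form for each coordinate of space-time.
In logarithmic variables each form is concentrated near the Bergman fan of the graph.
We translate the forms away from each other, as in the displacement rule of toric intersection theory \cite{FS}.
The translated fans meet in exactly one point, and in the limit the integral factors there.
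The second result guarantees that passing to this limit only changes the renormalization scheme.

We work throughout on flat space, with constant coefficients.
We do not evaluate the individual heat kernel integrals, nor decide whether they are rational.
These numbers depend on the scheme, whereas the existence of a quantization does not.

\subsection*{Notation and conventions}

\begin{itemize}
\item We fix $d\geq1$ and $k\in\{0,1\}$, and put $N=d+k$ and $M=\CC^d\times\RR^k$.
\item A \emph{graph} $\Gamma$ is finite and connected, with at least one edge. Multiple edges and self-edges are allowed. It has edge set $E$, with $m=|E|$ edges, $n$ vertices and $\ell=m-n+1$ loops. Subgraphs are identified with their sets of edges.
\item If an edge $e$ is directed from $e^-$ to $e^+$, then $\partial e=e^+-e^-$. For a function $z$ on the vertices, $z_e=z_{e^+}-z_{e^-}$.
\item For a real vector space $Z$, we write $\det Z$ for its orientation line, placed in degree $\dim Z$. Orientation lines, forms and integrals all obey the Koszul sign rule.
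\item Functionals of the fields are taken modulo constants.
\end{itemize}

\section{Holomorphic field theories and graph weights}

In this section we recall the theories under study.
We then describe a Lie algebra of graphs that acts on the local functionals of all of them.
Anomalies will be elements of degree one in this Lie algebra, and changes of scheme will be elements of degree zero.

\subsection{Fields and local functionals}

Let $V$ be a finite dimensional graded vector space with a nondegenerate graded skew pairing of degree $N-1$.
Let $Q^{hol}$ be a holomorphic differential operator on $V$-valued functions, with constant coefficients, which has degree one, squares to zero, and is skew self-adjoint.
The complex of fields is
\[
\Omega^{0,*}(\CC^d)\,\widehat\otimes\,\Omega^*(\RR^k)\otimes V,\qquad Q=\bar\partial+\dd_{dR}+Q^{hol}.
\]
This is the setting of \cite[\S3]{Wil} when $k=0$, and of \cite{WW} when $k=1$.

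Let $\cA$ be the graded symmetric algebra on the holomorphic jet coordinates $\varphi^A_{\mathbf i}=\partial_z^{\mathbf i}\varphi^A$, completed with respect to polynomial degree.
Let $D_1,\ldots,D_d$ be the total derivatives.
The space of \emph{holomorphic local functionals} is
\[
\fh=\Big(\cA\big/\big(\CC+\textstyle\sum_iD_i\cA\big)\Big)[N].
\]
An element is evaluated on a field by using the wedge product and integrating against $\dd^dz$.
An \emph{interaction} is an element $I\in\fh[[\hbar]]$ of degree zero that is at least cubic modulo $\hbar$.

\subsection{The Lie algebra of weights}

Let $Y$ be the space of real $1$-chains of a graph $\Gamma$, let $H$ be the space of cycles, and let $B$ be the space of functions $\lambda$ on the vertices with $\sum_v\lambda_v=0$.
They form an exact sequence
\[
0\to H\to Y\xrightarrow{\ \partial\ }B\to0 .
\]
One should think of $y\in Y^d$ as the holomorphic momenta on the edges, and of $\lambda\in B^d$ as the momenta at the vertices.
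We write $\cO$ for complex valued polynomial functions.

\begin{dfn}
A \emph{weight} for $\Gamma$ is an $\cO(B^d)$-linear map $a:\cO(Y^d)\to\cO(B^d)$ that raises polynomial degree by $d\ell$.
The space of weights is denoted $\Wt(\Gamma)$.
A \emph{coefficient} of $a$ is a coefficient of one of the polynomials $a(f)$.
\end{dfn}

A weight is a rule for integrating $f$ over the fibre $\partial y=\lambda$, and weights compose as in Fubini's theorem.
Let $S\subsetneq E$ be a nonempty connected subgraph.
Write $y=(y',y'')\in Y(S)\oplus Y(\Gamma/S)$, and let $\bar\lambda$ be the image of $\lambda$ in $B(\Gamma/S)$.
For $a\in\Wt(\Gamma/S)$ and $b\in\Wt(S)$ we set
\begin{equation}\label{eq:comp}
(a\circ b)(f)(\lambda)=a\Big(y''\mapsto b\big(f(-,y'')\big)(\lambda-\partial y'')\Big)(\bar\lambda).
\end{equation}
To be precise, the map $(\lambda',y'')\mapsto(\lambda'+\partial y'',y'')$ identifies $B(S)\oplus Y(\Gamma/S)$ with $B(\Gamma)\times_{B(\Gamma/S)}Y(\Gamma/S)$.
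We apply $b$, make this identification, and apply $a$, extending scalars both times.

Put $\ori(\Gamma)=\det(\RR^E)\otimes\det(H^N)^{-1}$.
This line has degree $m-N\ell$, and there is a canonical isomorphism $\ori(\Gamma/S)\otimes\ori(S)\cong\ori(\Gamma)$.
Define
\[
\fg=\prod_\Gamma\big(\Wt(\Gamma)\otimes\ori(\Gamma)\big)^{\Aut\Gamma},\qquad (a\circ b)_\Gamma=\sum_Sa_{\Gamma/S}\circ b_S ,
\]
where the product is over isomorphism classes and is taken in each degree.
The associator $(a\circ b)\circ c-a\circ(b\circ c)$ is a sum over pairs of vertex-disjoint subgraphs, so it is graded symmetric in $b$ and $c$.
Thus the graded commutator of $\circ$ makes $\fg$ a graded Lie algebra.
We write $\fg_\ell$ for its part of loop order $\ell$, and $\fg^j$ for its part of degree $j$.
Only finitely many graphs have a given degree and loop order.

For the segment, the graph with two vertices and one edge, we have $Y=B$.
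The identity weight on it is an element $w_0\in\fg^1_0$ with $w_0\circ w_0=0$.
We put $\delta=[w_0,-]$.

\begin{dfn}
A \emph{solution} is an element $a=w_0+a_1+a_2+\cdots$ of degree one, with $a_\ell\in\fg_\ell$, such that $a\circ a=0$.
Two solutions are \emph{equivalent} if one is obtained from the other by $\exp(\ad g)$ for some $g\in\fg^0$.
\end{dfn}

The equation $a\circ a=0$ is the system of quadratic identities of \cite{BGKWY,GKW}.
Every graph of degree zero has $\ell\geq1$, so $\exp(\fg^0)$ is a pro-unipotent group.

\subsection{The action on local functionals}

Let $\omega^{AA'}$ be the inverse of the pairing on $V$.
Place a copy of $\cA$ at each vertex of $\Gamma$, and consider the contractions
\[
c_e=\sum\omega^{AA'}\,y_e^{\mathbf i}\,(-y_e)^{\mathbf j}\Big(\frac{\partial}{\partial\varphi^A_{\mathbf i}}\Big)_{e^-}\Big(\frac{\partial}{\partial\varphi^{A'}_{\mathbf j}}\Big)_{e^+},\qquad c_\Gamma=\prod_ec_e:\cA^{\otimes n}\to\cA^{\otimes n}\otimes\cO(Y^d).
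\]
All tensor products here are completed in the polynomial degree.
A weight $a_\Gamma$ gives an operation $\fh^{\otimes n}\to\fh$ as follows.
Apply $c_\Gamma$, apply $a_\Gamma$, replace $\lambda_v$ by the total derivative $D_v$ acting at the vertex $v$, and multiply the $n$ factors.

Exchanging two edges changes this operation by $(-1)^{N-1}$.
Reversing an edge or exchanging two vertices changes it by $(-1)^N$.
These are the usual signs of graph complexes \cite{Willw}.
Since $\det Y\cong\det B\otimes\det H$, they are exactly the signs carried by $\ori(\Gamma)$.
Each $a\in\fg$ therefore defines a formal vector field on $\fh[[\hbar]]$, namely
\[
a(I)=\sum_\Gamma\frac{\hbar^{\ell(\Gamma)}}{|\Aut\Gamma|}\,a_\Gamma(I,\ldots,I).
\]
We normalize $\omega$ so that $w_0(I)=\frac12\{I,I\}$.

\begin{lem}\label{lem:action}
These vector fields are well defined and commute with $Q^{hol}$.
The derivative of $a(I)$ in the direction $b(I)$ is $(a\circ b)(I)$.
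\end{lem}

\begin{proof}
Commuting a total derivative past the operators $\partial/\partial\varphi^A_{\mathbf i}$ gives
\begin{equation}\label{eq:shift}
c_\Gamma\,D_v=\big(D_v-(\partial y)_v\big)\,c_\Gamma .
\end{equation}
A weight is $\cO(B^d)$-linear, and $\lambda_v$ is set equal to $D_v$.
So a total derivative in any input gives zero.
The relation $\sum\lambda_v=0$ is respected because $\sum D_v$ is a total derivative of the output.
Skew self-adjointness of $Q^{hol}$ says that it commutes with each $c_e$.

Now insert $b_S(I,\ldots,I)$ at a vertex of a graph $\Gamma'$.
By the Leibniz rule, the edges of $\Gamma'$ at that vertex are distributed over the vertices of $S$ in all ways.
This produces the graphs $\Gamma\supset S$ with $\Gamma/S=\Gamma'$.
By \eqref{eq:shift}, moving the new contractions past the derivatives produced by $b_S$ replaces $\lambda$ by $\lambda-\partial y''$.
This is the rule \eqref{eq:comp}.
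The symmetry factors agree by counting the orbits of $\Aut\Gamma$ on subgraphs.
\end{proof}

\section{Regularization at all loops}

We now describe the solution $w\in\fg$ that comes from Costello's heat kernel regularization \cite{Cos}.
The first two subsections restate, with proofs, results of \cite{BGKWY,GKW,Wang,WW} in the form that we need.
In the third we deform $w$.

\subsection{Forms on Schwinger space}

Give each edge a Schwinger parameter $t_e=e^{-x_e}>0$.
For each ordering $e_1,\ldots,e_m$ of the edges, use the coordinates
\[
q_j=(t_{e_j}/t_{e_{j+1}})^{1/2}\quad(j<m),\qquad q_m=t_{e_m}^{1/2},
\]
and allow them to vanish.
These charts glue to a manifold with corners.
It has one boundary face for each nonempty $S\subset E$, given by $q_j=0$ when $S=\{e_1,\ldots,e_j\}$.
The closure of $(0,L]^E$ is a finite union of cubes.

The face $S=E$ is a compactification $\overline\Sigma_\Gamma$ of
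\[
\Sigma_\Gamma=\RR^E/\RR\one ,
\]
the space of the $x_e$ modulo constants.
It has a face $\overline\Sigma_{\Gamma/S}\times\overline\Sigma_S$ for each nonempty $S\subsetneq E$.
Translations of $\Sigma_\Gamma$ rescale the $q_j$, so they extend smoothly to $\overline\Sigma_\Gamma$.

Regard $t_e$ as a resistance.
Let $\sigma:B\to Y$ send $\lambda$ to the electrical current, the unique $y$ with $\partial y=\lambda$ such that $(t_ey_e)$ is a gradient.
Kirchhoff's formula says that
\[
\sigma=\sum_Tp_T\,\sigma_T,\qquad p_T=\frac{\prod_{e\in T}t_e^{-1}}{\sum_{T'}\prod_{e\in T'}t_e^{-1}},
\]
where $T$ runs over spanning trees and $\sigma_T\lambda$ is the unique flow supported on $T$.
We also need the $(n-1)$-plane
\[
U=\big\{(s_e/\sqrt{t_e})_{e\in E}\ :\ s\text{ a real function on the vertices}\big\}\subset Y .
\]
Its unit Pl\"ucker coordinates are $\pm\sqrt{p_T}$ on spanning trees, and zero on other sets of edges.

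Two $\ell$-forms on $\Sigma_\Gamma$ are attached to these data.
Both depend on an orientation of $H$.
\begin{itemize}
\item For $f\in\cO(Y)$ and $\lambda\in B$, let $\alpha_\Gamma(f)(\lambda)$ be the pullback of $f\cdot\mathrm{vol}_H$ under the map $\Sigma_\Gamma\to\partial^{-1}(\lambda)$, $x\mapsto\sigma\lambda$. The volume form is normalized by the lattice of integral cycles.
\item Let $\beta_\Gamma$ be the integral of $\prod_e\pi^{-1/2}e^{-u_e^2}\dd u_e$ over the fibres of the bundle $U$, where the $u_e$ are the coordinates on $Y$.
\end{itemize}
Both are closed, since they are obtained from forms of top degree.
The symmetry $u\mapsto-u$ shows that $\beta_\Gamma=0$ when $\ell$ is odd.
For $i\leq d$ let $\alpha^i_\Gamma$ be $\alpha_\Gamma$ acting on the $i$th copy of $Y$ in $Y^d$.
If $k=1$, let $\alpha^N_\Gamma=\beta_\Gamma$.

\begin{lem}\label{lem:forms}
Each $\alpha^i_\Gamma$ is the pullback of a smooth form under the map $x\mapsto(\sqrt{p_T})_T$.
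This map extends smoothly to $\overline\Sigma_\Gamma$, and hence so do $\sigma$, $U$ and the $\alpha^i_\Gamma$.
On the face of a connected subgraph $S$ we have
\[
\alpha^i_\Gamma=\alpha^i_{\Gamma/S}\circ\alpha^i_S ,
\]
where $\circ$ is the wedge product in the case of $\beta$.
On the face of a disconnected $S$, all the $\alpha^i_\Gamma$ are pulled back from $\overline\Sigma_{\Gamma/S}\times\prod_j\overline\Sigma_{S_j}$, where the $S_j$ are the components of $S$.
\end{lem}

\begin{proof}
The first claim holds because $\sigma$ is polynomial in the $\sqrt{p_T}$, and $\beta_\Gamma$ is pulled back from the oriented Grassmannian, a closed submanifold of Pl\"ucker space.

In a chart, the exponent of $q_j$ in $\prod_{e\in T}t_e^{-1/2}$ is $-|T\cap\{e_1,\ldots,e_j\}|$.
The greedy spanning tree maximizes all these cardinalities at once.
Dividing by its monomial writes $\sqrt{p_T}$ as a monomial over the square root of one plus a sum of squares of monomials.
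This is smooth.

On the face $S$, the surviving trees are the unions of spanning trees of $\Gamma/S$ and of the $S_j$, and $p_T$ is the product of the corresponding probabilities.
This proves the last claim.
If $S$ is connected, it gives $U=U_{\Gamma/S}\oplus U_S$, so $\beta_\Gamma$ factors.
It also gives $y''=\sigma_{\Gamma/S}\bar\lambda$ and $y'=\sigma_S(\lambda-\partial y'')$.
The terms of $\dd y'$ that involve $\dd y''$ vanish against the volume form of $\Gamma/S$, so $\alpha_\Gamma$ factors as in \eqref{eq:comp}.
\end{proof}

An orientation of $\RR^E=\RR\one\oplus\Sigma_\Gamma$ orients $\Sigma_\Gamma$.
We may therefore define
\[
w_\Gamma=\int_{\Sigma_\Gamma}\alpha^1_\Gamma\wedge\cdots\wedge\alpha^N_\Gamma\ \in\ \Wt(\Gamma)\otimes\ori(\Gamma).
\]
This vanishes unless $m=N\ell+1$, so $w\in\fg^1$.
For $k=0$ it is integration over the ``operatope'' of \cite{BGKWY}.

\subsection{The quantum master equation}

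Let $P_{\epsilon<L}$ be the heat kernel propagator of the flat metric, and let $W(P_{\epsilon<L},I)$ be the sum over connected Feynman graphs, as in \cite{Cos,Wil}.
The Feynman rules contribute a fixed nonzero constant for each loop of $w$.
We absorb it by rescaling $\hbar$ in the definition of $a(I)$.

\begin{prop}\label{prop:qme}
For every interaction $I$, the limit $I[L]=\lim_{\epsilon\to0}W(P_{\epsilon<L},I)$ exists.
It satisfies the QME if and only if $Q^{hol}I+w(I)=0$.
\end{prop}

\begin{proof}
Let $(z,s)$ be the coordinates on $M$.
Up to normalization, the heat kernel and the integrand of the propagator are the components without and with $\dd t$ of the form
\[
P=e^{-z\cdot y}\,\dd^dy\,\big(\pi^{-1/2}e^{-u^2}\dd u\big)^k,\qquad y=\bar z/t,\quad u=s/\sqrt t .
\]
It is closed under $\bar\partial+\dd_{dR}+\dd_t$.
Holomorphic derivatives at the two ends of an edge multiply $P$ by $\pm y$, so the Feynman rules produce the operator $c_\Gamma$.
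The contribution of $\Gamma$ is thus a sum of integrals over $[\epsilon,L]^E$ of forms
\[
\Psi=\int_{M^n}f(y)\,\Phi\prod_eP_e .
\]
Here $f\in\cO(Y^d)$, and $\Phi$ is the product of $\prod_v\dd^dz_v$ with derivatives of compactly supported external fields.

We claim that $\Psi$ extends smoothly to the boundary.
Fix a vertex $v_0$ carrying an external field, and put $\lambda=\partial y$.
Since $(t_ey_e)=(\bar z_e)$ is a gradient, $y=\sigma\lambda$.
In $\dd y=\sigma\,\dd\lambda+(\dd\sigma)\lambda$ the second term lies in $H^d$.
Hence
\[
f(y)\prod_ee^{-z_e\cdot y_e}\dd^dy_e=\prod_{v\neq v_0}e^{-(z_v-z_{v_0})\cdot\lambda_v}\dd^d\lambda_v\ \wedge\ (\alpha^1_\Gamma\wedge\cdots\wedge\alpha_\Gamma^d)(f)(\lambda).
\]
Since every $\dd\lambda_v$ is present, we may replace each $\dd\bar z_e$ in $\Phi$ by $\dd(t_e\sigma_e)\lambda$.
Integration by parts then replaces each polynomial factor $\lambda_v$ by $\partial/\partial z_v$ acting on $\Phi$.
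What remains in the holomorphic directions is the standard Gaussian measure in the variables $z_e/\sqrt{t_e}$, which range over $U\otimes\CC^d$.
In the real direction, $u$ ranges over $U$.

The relative positions of the vertices are smooth functions on the bundle $U\otimes(\CC^d\oplus\RR^k)$, and they vanish over the face $S=E$.
By Lemma \ref{lem:forms}, $\Psi$ is the fibre integral of a smooth and rapidly decreasing form.
This proves the claim, and with it the existence of $I[L]$.
It also shows that the restriction of $\Psi$ to the face $S=E$ is
\begin{equation}\label{eq:face}
\int_M\Big((\alpha^1_\Gamma\wedge\cdots\wedge\alpha^N_\Gamma)(f)(\partial/\partial z)\,\Phi\Big)\Big|_{\text{diagonal}} .
\end{equation}

Near an interior point of any other face $S$, the factors $P_e$ with $e\notin S$ are smooth and can be absorbed in $\Phi$.
We may then apply \eqref{eq:face} to each component of $S$.
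If $S$ is disconnected, the result is pulled back from a space of smaller dimension than the face, and it integrates to zero.
If $S$ is connected, its integral is the Feynman integral of $\Gamma/S$ with $w_S(I,\ldots,I)$ at the contracted vertex.

Apply Stokes' theorem on the closure of $(0,L]^E$ and sum over graphs.
The form $\dd\Psi$ accounts for $(\bar\partial+\dd_{dR})I[L]$, and the faces $t_e=L$ account for $\hbar\Delta_LI[L]+\frac12\{I[L],I[L]\}_L$.
The operator $Q^{hol}$ commutes with the propagator.
We obtain
\[
QI[L]+\hbar\Delta_LI[L]+\tfrac12\{I[L],I[L]\}_L=\Theta[L],
\]
where $\Theta[L]$ is the sum of Feynman graphs with $\Theta=Q^{hol}I+w(I)$ at one vertex and $I$ at the others.
Give the fields weight one and $\hbar$ weight two.
Self-edges contribute zero, and each vertex labelled by $I$ raises the weight.
So the lowest term of $\Theta[L]$ is that of $\Theta$, and one vanishes exactly when the other does.
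\end{proof}

\subsection{Displacing the Schwinger parameters}

Nothing in Lemma \ref{lem:forms} requires the $N$ forms to be evaluated at the same point.
For $\xi=(\xi^1,\ldots,\xi^N)\in(\RR^E)^N$, put
\[
w^\xi_\Gamma=\int_{x\in\Sigma_\Gamma}\alpha^1_\Gamma(x+\xi^1)\wedge\cdots\wedge\alpha^N_\Gamma(x+\xi^N).
\]
This amounts to giving each edge its own flat metric.
Let $\mu$ be a finitely supported probability measure on $\RR^N$.
Define $w^\mu\in\fg^1$ by averaging $w_\Gamma^\xi$, where the vectors $(\xi^1_e,\ldots,\xi^N_e)$ are drawn from $\mu$ independently for the different edges.

\begin{lem}\label{lem:displace}
The elements $w$ and $w^\mu$ are solutions.
If $k=1$, their one-loop terms vanish.
The difference $w^\mu_{k+1}-w_{k+1}$ is $\delta$-exact.
\end{lem}

\begin{proof}
Replace $\xi$ by $\theta\xi$, and treat $\theta\in[0,1]$ as a further variable when pulling back the forms.
Integrating over $\Sigma_\Gamma$ and averaging gives a $\fg$-valued form $\tilde w=w^\theta+\dd\theta\,g^\theta$ on $[0,1]$, of total degree one.
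The family $w^\theta$ joins $w$ to $w^\mu$.

Apply Stokes' theorem to $\overline\Sigma_\Gamma$.
By Lemma \ref{lem:forms}, the faces with $S$ disconnected contribute nothing, for dimension reasons.
For connected $S$ we have $\RR^E=\RR\one_{E\setminus S}\oplus\Sigma_{\Gamma/S}\oplus\RR\one_S\oplus\Sigma_S$, and $\one_S$ points outward.
With the Koszul rule, the boundary orientation therefore differs from the product orientation by a sign independent of $\Gamma$ and $S$.
The displacements on $S$ and on $E\setminus S$ are independent, so the face contributes $\tilde w_{\Gamma/S}\circ\tilde w_S$.
Thus $\dd\tilde w=\pm\tilde w\circ\tilde w$, which says that
\[
w^\theta\circ w^\theta=0,\qquad \partial_\theta w^\theta=\pm[w^\theta,g^\theta].
\]
Both $w^\theta-w_0$ and $g^\theta$ begin in loop order $k+1$, because $\beta_\Gamma=0$ for $\ell=1$.
So $\partial_\theta w^\theta_{k+1}=\pm\delta g^\theta_{k+1}$, and we integrate over $\theta$.
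\end{proof}

\section{Anomalies as iterated residues}

In this section we define an explicit element $r\in\fg^1$ and state the main theorem.
We then show that $r$ is a limit of the solutions $w^\mu$.

\subsection{Merging sequences}

\begin{dfn}
A graph is \emph{Laman} if $m=N\ell+1$ and every nonempty connected subgraph $S$ satisfies $|S|\geq N\ell(S)+1$.

A \emph{merging sequence} of a graph is an ordered partition $\tau=(A_1,\ldots,A_{n-1})$ of $E$ into nonempty blocks, such that $A_j$ is the set of all edges joining some two distinct vertices of $\Gamma/(A_1\cup\cdots\cup A_{j-1})$.
\end{dfn}

For $N=2$ these are the Laman graphs of rigidity theory.

Call $x\in\RR^E$ an \emph{ultrametric} if its minimum on every simple cycle of $\Gamma$ is attained at least twice.
The ultrametrics form the Bergman fan $\Berg\subset\Sigma_\Gamma$ of the graph \cite{AK}.
Let $\tau=(A_1,A_2,\ldots)$ be the level sets of $x$, in decreasing order of value.
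Then $x$ is an ultrametric exactly when, for each $j$, no edge of $A_j$ is a self-edge of $\Gamma/(A_1\cup\cdots\cup A_{j-1})$.
In that case contracting each level lowers the number of vertices, so there are at most $n-1$ levels.
Hence the space
\[
\cN_\tau=\RR^E/\{\text{vectors constant on each }A_j\}
\]
has dimension at least $\ell$, with equality exactly when $\tau$ is a merging sequence.

Call $\xi\in(\RR^E)^N$ \emph{generic} if its $Nm$ coordinates are linearly independent over $\QQ$.
A \emph{cotree} is the complement of a spanning tree.

\begin{lem}\label{lem:point}
Let $m=N\ell+1$ and let $\xi$ be generic.
Consider the points $x\in\Sigma_\Gamma$ such that $x+\xi^1,\ldots,x+\xi^N$ are all ultrametrics.
If $\Gamma$ is not Laman there are none.
If $\Gamma$ is Laman there is exactly one, namely
\begin{equation}\label{eq:cramer}
x^*_e=\min\Big\{\sum_{i=1}^N\sum_{e'\in C_i}\xi^i_{e'}\ :\ E\setminus\{e\}=C_1\sqcup\cdots\sqcup C_N,\ \text{each $C_i$ a cotree}\Big\}.
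\end{equation}
The level sets of $x^*+\xi^i$ form a merging sequence $\tau_i$, and the projection $\Sigma_\Gamma\to\bigoplus_i\cN_{\tau_i}$ is an isomorphism.
\end{lem}

\begin{proof}
Suppose that $x$ is such a point, and let $\tau_i$ be the level sets of $x+\xi^i$.
The image of $\Sigma_\Gamma\to\bigoplus_i\cN_{\tau_i}$ is a rational subspace containing the class of $\xi$.
By genericity the map is onto.
So
\[
m-1\ \geq\ \sum_i\dim\cN_{\tau_i}\ \geq\ N\ell .
\]
The same argument applies to the restriction of $x$ to any connected subgraph, so $\Gamma$ is Laman.
For $\Gamma$ itself equality holds, which proves the last sentence of the lemma.
It also shows that $x$ is determined by the $\tau_i$, so there are finitely many such points.
If $x$ and $x'$ are two of them, then so is the coordinatewise minimum $\min(x,x'+c\one)$ for each $c\in\RR$.
This is a path in $\Sigma_\Gamma$ from $x'$ to $x$, so $x=x'$.

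Now let $\Gamma$ be Laman.
Edmonds' theorem \cite{Edm} says that a subset of a matroid is a union of $N$ independent sets if and only if each of its subsets $A$ satisfies $|A|\leq N\operatorname{rk}A$.
The cotrees are the bases of a matroid with $\operatorname{rk}A=\ell-b_1(E\setminus A)$.
For $A\subset E\setminus\{e\}$ the required inequality follows from the Laman condition, applied to the components of $E\setminus A$.
Since $|E\setminus\{e\}|=N\ell$, the partitions in \eqref{eq:cramer} exist.

For $\epsilon>0$, consider the $N\ell$ linear equations
\[
\sum_eh_e\,\epsilon^{\xi^i_e}X_e=0
\]
in $N\ell+1$ unknowns $X_e$, where $1\leq i\leq N$ and $h$ runs over an integral basis of $H$.
The signed maximal minors give a solution.
By Laplace expansion, $X_e$ is then a sum of terms $\pm\epsilon^c$, one for each partition in \eqref{eq:cramer}, with $c$ the sum displayed there.
These exponents are distinct, so $X_e\sim\pm\epsilon^{x^*_e}$ as $\epsilon\to0$.
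The equations hold for every cycle $h$, and their lowest order terms must cancel.
So the minimum of $x^*+\xi^i$ on each simple cycle is attained twice.
\end{proof}

\begin{rmk}
The lemma is an instance of known facts about intersections of tropical linear spaces \cite{Spe}, and \eqref{eq:cramer} is a tropical Cramer rule \cite{RST}.
For $N=2$, pairs of trees are attached to Laman graphs in a related way in \cite{BK,Cla}.
\end{rmk}

\subsection{The formula}

Let $\tau$ be a merging sequence.
Direct all the edges of each block $A_j$ the same way between the two vertices that it merges, and choose a reference edge $e_j\in A_j$.
The reference edges form a spanning tree.
So the $\zeta_j=z_{e_j}$ are coordinates on the space of points $z_v\in\CC$, one for each vertex, modulo translation.
Define $\rho_\tau:\cO(Y)\to\cO(B)$ and $\kappa_\tau\in\QQ$ by
\begin{equation}\label{eq:rho}
\rho_\tau\Big(\prod_ey_e^{\nu_e}\Big)=\Res_{\zeta_{n-1}=0}\cdots\Res_{\zeta_1=0}\ e^{\sum_v\lambda_vz_v}\prod_e\frac{\nu_e!}{z_e^{\nu_e+1}},\qquad
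\kappa_\tau=\prod_j\frac{1-(-1)^{|A_j|}}{2^{|A_j|}} .
\end{equation}
The remaining $\ell$ edges give coordinates $y_e$ on $H$, and coordinates $x_e-x_{e_j}$ (for $e\in A_j$) on $\cN_\tau$.
We use them to identify $\cN_\tau$ with $H$.

For $\Gamma$ Laman and $\xi$ generic, Lemma \ref{lem:point} now gives an isomorphism $\Sigma_\Gamma\cong H^N$.
It singles out a generator $o\in\ori(\Gamma)$, the one for which it preserves orientation.
Put
\[
r_\Gamma^\xi=(\kappa_{\tau_N})^k\ \rho_{\tau_1}\otimes\cdots\otimes\rho_{\tau_d}\otimes o\ \in\ \Wt(\Gamma)\otimes\ori(\Gamma),
\]
where the first factor is omitted if $k=0$.
Put $r^\xi_\Gamma=0$ if $\Gamma$ is not Laman.
Lemma \ref{lem:limit} below shows that $r_\Gamma^\xi$ is a weight, and that it does not depend on the directions or the reference edges.

An ordering $<$ numbers the edges $1,\ldots,m$.
Fix a transcendental number $K>2$, and let $r^<_\Gamma$ be $r^\xi_\Gamma$ for $\xi^i_e=K^{Ne+i}$.
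To find the $\tau_i$ from \eqref{eq:cramer} one only compares sums of distinct powers of $K$, and such comparisons are lexicographic.
So the $\tau_i$ do not depend on $K$.
They are also unchanged if $1,\ldots,m$ are replaced by any increasing sequence of integers.

\begin{dfn}
The \emph{residue weight} $r\in\fg^1$ is given by $r_\Gamma=\frac1{m!}\sum_<r^<_\Gamma$.
\end{dfn}

Our main result is that $r$ computes the anomaly.

\begin{thm}\label{thm:main}
The element $r$ is a solution, and it is equivalent to $w$.

Moreover, there is an element $\chi\in\fg^0$, depending only on $d$ and $k$, with the following property.
For every $(V,Q^{hol})$, the map $F(I)=I+\chi(I)$ is a bijection of the set of interactions, equal to the identity modulo $\hbar$, and
\begin{equation}\label{eq:intertwine}
Q^{hol}F(I)+w(F(I))=\dd F_I\big(Q^{hol}I+r(I)\big).
\end{equation}
In particular, $F(I)[L]$ satisfies the quantum master equation if and only if
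\begin{equation}\label{eq:algqme}
Q^{hol}I+\sum_{\Gamma\ \mathrm{Laman}}\frac{\hbar^{\ell(\Gamma)}}{|\Aut\Gamma|\;|E(\Gamma)|!}\sum_<r^<_\Gamma(I,\ldots,I)=0 .
\end{equation}
\end{thm}

Since $\dd F_I$ is the identity modulo $\hbar$, the first nonzero term on the left of \eqref{eq:algqme} equals the first nonzero anomaly of $F(I)$.
Since all coefficients of $r$ are rational, we also obtain the following.

\begin{cor}
A classical interaction $I_0$ can be corrected by holomorphic local functionals so as to satisfy the QME if and only if \eqref{eq:algqme} has a solution $I\equiv I_0\bmod\hbar$.
This property is preserved when a field automorphism of $\CC$ is applied to the coefficients of $\omega$, $Q^{hol}$ and $I_0$.
\end{cor}

\begin{eg}\emph{Chiral theories.}
Let $d=1$ and $k=0$.
The Laman graphs are those with two vertices and no self-edges, and each has a single merging sequence.
Formula \eqref{eq:rho} is Wick's theorem for the residue of an operator product, and \eqref{eq:algqme} is the equation of \cite{Li}.
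\end{eg}

\begin{eg}\emph{The triangle.}
Let $d=2$ and $k=0$, and order the edges of a triangle $1<2<3$.
Then $\tau_1=(\{1\},\{2,3\})$ and $\tau_2=(\{3\},\{1,2\})$.
Label each vertex by the opposite edge, and let superscripts denote the two coordinates.
We find $r^<_\Gamma(1)=\pm\lambda^1_1\lambda^2_3$.
The average over the six orderings is $\pm\frac12(\lambda^1_1\lambda^2_3-\lambda^2_1\lambda^1_3)$.
This gives the holomorphic ABJ anomaly $\int\mathrm{Tr}(\alpha\,\partial A\,\partial A)$ of \cite{Wil}.
\end{eg}

\begin{eg}\emph{A nonplanar graph with four loops.}
With $d=2$ and $k=0$ again, take $K_{3,3}$ on the vertices $a,b,c$ and $1,2,3$.
It has no triangles and no bivalent vertices.
For the ordering $a1<a2<b1<b2<c2<c1<a3<b3<c3$ one finds
\begin{align*}
\tau_1&=(\{b1\},\{a1\},\{a2,b2\},\{c1,c2\},\{a3,b3,c3\}),\\
\tau_2&=(\{c3\},\{b3\},\{b1,c1\},\{b2,c2\},\{a1,a2,a3\}).
\end{align*}
Up to sign, $r_\Gamma^<(1)$ is the product of
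\begin{align*}
\rho_{\tau_1}(1)&=\tfrac12\lambda_2\lambda_c\lambda_3^2+\tfrac14\lambda_c^2\lambda_3^2+\tfrac16(\lambda_2+\lambda_c)\lambda_3^3+\tfrac1{24}\lambda_3^4,\\
\rho_{\tau_2}(1)&=\tfrac12\lambda_1\lambda_2\lambda_a^2+\tfrac16(\lambda_1+\lambda_2)\lambda_a^3+\tfrac1{24}\lambda_a^4 .
\end{align*}
In these two lines superscripts are powers.
The first is evaluated on the first components of the momenta, and the second on the second components.
\end{eg}

\subsection{The tropical limit}

The proof of Theorem \ref{thm:main} has an analytic step and a cohomological one.
The analytic step is the next lemma.

\begin{lem}\label{lem:limit}
Let $m=N\ell+1$.
\begin{enumerate}
\item Each coefficient of $w^\xi_\Gamma$ is a bounded function of $\xi\in(\RR^E)^N$.
\item If $\xi$ is generic, then $w_\Gamma^{\theta\xi}\to r^\xi_\Gamma$ coefficientwise as $\theta\to+\infty$.
\end{enumerate}
\end{lem}

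\begin{proof}
We evaluate all weights on a fixed monomial $f$ and a fixed $\lambda$.
A self-edge carries no current, so if $\Gamma$ has one then $\alpha_\Gamma=0$, and $\Gamma$ is not Laman.
We assume from now on that there are none.

By Lemma \ref{lem:forms}, the integrand of $w_\Gamma^\xi$ is a finite sum of terms $b\;\dd G_1\wedge\cdots\wedge\dd G_{m-1}$.
Here $b$ is bounded independently of $\xi$, and each $G_j$ is a function $\sqrt{p_T(x+\xi^i)}$ with values in $[0,1]$.
The equations $G_j=\text{const}$ are polynomial of degree at most $n-1$ in the $m-1$ variables $e^{x_e-x_{e_1}}$.
By B\'ezout's theorem they have at most $(n-1)^{m-1}$ nondegenerate solutions.
The area formula bounds $\int|\dd G_1\wedge\cdots\wedge\dd G_{m-1}|$ by this number, which proves (1).

For (2), we measure forms in a constant frame of $\Sigma_\Gamma$, and distances in the supremum norm.
The letter $C$ denotes constants independent of $x$ and $\theta$.

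\emph{Step 1: decay away from the fan.}
We claim that
\begin{equation}\label{eq:decay}
|\alpha^i_\Gamma(x)|\leq C\,e^{-\dist(x,\Berg)/2}.
\end{equation}
Let $T$ be a spanning tree maximizing $\sum_{e\in T}x_e$.
For each edge $e$, let $x_e+\gamma_e$ be the minimum of $x$ along the path in $T$ joining the ends of $e$.
Then $\gamma\geq0$ and $x+\gamma$ is an ultrametric.
So $\max_e\gamma_e\geq\dist(x,\Berg)$.
For $e\notin T$, the current $y=\sigma\lambda$ and the vectors $u\in U$ satisfy
\[
y_e=\sum_{e'}\pm e^{x_e-x_{e'}}y_{e'},\qquad u_e=\sum_{e'}\pm e^{(x_e-x_{e'})/2}u_{e'},
\]
where $e'$ runs over that path.
The exponential factors and their derivatives are $O(e^{-\gamma_e/2})$.
By Kirchhoff's formula, the currents and their derivatives are bounded.
Since $\mathrm{vol}_H=\pm\prod_{e\notin T}\dd y_e$, this gives \eqref{eq:decay} for $\alpha_\Gamma$.
For $\beta_\Gamma$, use the $u_{e'}$ with $e'\in T$ as coordinates on $U$.
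The remaining factors $\dd u_e$ then contribute only their derivatives in $x$, and the same bound follows.

\emph{Step 2: decay at infinity.}
Let $R(x)=\max x-\min x$.
There is a nonempty $S\subsetneq E$ such that the values of $x$ on $S$ exceed all the others by at least $R(x)/m$.
For $x+\theta\xi^i$ this gap is at least $R(x)/m-2\theta|\xi|$.
Suppose that this is positive, and use the chart given by the decreasing order of $x+\theta\xi^i$.
There all $q_j\leq1$, and the constant vector field $\one_S$ is $-\frac12q_j\,\partial/\partial q_j$ for $j=|S|$.
As $\alpha^i_\Gamma$ is smooth in the chart, its contraction with $\one_S$ is $O(q_j)$.
A form of top degree is determined by its contraction with $\one_S$.
So the integrand of $w^{\theta\xi}_\Gamma$ is at most
\[
C\exp\big(\theta|\xi|-R(x)/2m\big).
\]
For a large constant $c$, the integral over $R(x)\geq c\theta$ therefore tends to zero.

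\emph{Step 3: localization.}
The function $\psi(x)=\sum_i\dist(x+\xi^i,\Berg)$ is continuous and piecewise linear on the compact polytope $R\leq c$.
Since $\Berg$ is a cone, \eqref{eq:decay} bounds the integrand by $Ce^{-\theta\psi(x/\theta)/2}$.
If $\Gamma$ is not Laman, then $\psi$ has no zero by Lemma \ref{lem:point}, and the integral tends to zero.

If $\Gamma$ is Laman, take $c>R(x^*)$.
The only zero of $\psi$ is $x^*$, so $\psi(x)\geq c'|x-x^*|$ on the polytope for some $c'>0$.
Substitute $x=\theta x^*+x'$.
On the region $R(x)\leq c\theta$ the integrand is now dominated by $Ce^{-c'|x'|/2}$.
As $\theta\to\infty$, the point $\theta(x^*+\xi^i)+x'$ tends to the corner of $\overline\Sigma_\Gamma$ indexed by $\tau_i=(A_1,\ldots,A_{n-1})$.
The interior of this corner is $\cN_{\tau_i}=\prod_j\Sigma_{A_j}$, where each $A_j$ is regarded as a graph with two vertices.
By Lemma \ref{lem:forms}, applied repeatedly, the $i$th form tends to the pullback from $\cN_{\tau_i}$ of
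\begin{equation}\label{eq:corner}
\alpha^i_{A_{n-1}}\circ\cdots\circ\alpha^i_{A_1}.
\end{equation}
Recall that $\Sigma_\Gamma\cong\bigoplus_i\cN_{\tau_i}$.
By dominated convergence and Fubini's theorem, the limit of $w_\Gamma^{\theta\xi}$ is $o$ times the product over $i$ of the integrals of \eqref{eq:corner} over $\cN_{\tau_i}$.

\emph{Step 4: graphs with two vertices.}
Let $A$ consist of parallel edges, all directed the same way, carrying total current $\eta$.
Then $y_e=\eta\,p_e$, where $p_e=e^{x_e}/\sum_{e'}e^{x_{e'}}$.
The map $x\mapsto p$ is a diffeomorphism from $\Sigma_A$ to the open simplex, and it preserves orientation in our coordinates.
Put $\nu=\sum_e\nu_e+|A|-1$.
Dirichlet's integral gives
\[
\int_{\Sigma_A}\alpha_A\Big(\prod_ey_e^{\nu_e}\Big)=\frac{\eta^\nu}{\nu!}\prod_e\nu_e!=\Res_{\zeta=0}\ e^{\eta\zeta}\prod_e\frac{\nu_e!}{\zeta^{\nu_e+1}} .
\]
Under the substitution $y_e^{\nu_e}\mapsto\nu_e!/z_e^{\nu_e+1}$, multiplication by $e^{-\zeta y_e}$ becomes the translation of $z_e$ by $\zeta$.
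So the first residue in \eqref{eq:rho} is the weight just computed for $A_1$, evaluated at $\eta=(\lambda-\partial y'')_v$, where $v$ is the head of $A_1$.
This is the composition \eqref{eq:comp}.
By induction, the integral of \eqref{eq:corner} is $\rho_{\tau_i}$ for $i\leq d$.

Finally, the lines $U$ of the graph $A$ sweep out the positive orthant once with positive orientation, and the negative orthant once with orientation $(-1)^{|A|-1}$.
Each orthant has Gaussian measure $2^{-|A|}$.
So for $k=1$ and $i=N$ the integral of \eqref{eq:corner} is $\kappa_{\tau_N}$.
\end{proof}

\begin{cor}\label{cor:approx}
There is a sequence of finitely supported probability measures $\mu$ along which $w^\mu\to r$ coefficientwise.
\end{cor}

\begin{proof}
Let $\mu(J,\theta)$ be the uniform measure on the points $\theta\,(K^{Nj+1},\ldots,K^{Nj+N})$, for $1\leq j\leq J$.
The labels $j$ drawn by the edges of $\Gamma$ are distinct with probability at least $1-m^2/J$.
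In that case the displacement is generic, and the induced ordering of the edges is uniformly distributed.
Apply Lemma \ref{lem:limit}(2) to this event and Lemma \ref{lem:limit}(1) to its complement.
For each coefficient of $w^{\mu(J,\theta)}-r$, the upper limit of its absolute value as $\theta\to\infty$ is $O(1/J)$.
Countably many coefficients span all the others, so a diagonal sequence converges.
\end{proof}

\section{Rigidity of the quadratic identities}

It remains to show that the limit $r$ is equivalent to $w$.
For this we compute the cohomology of $(\fg,\delta)$.

\subsection{Comparison with Kontsevich's graph complex}

Call a graph $G$ a \emph{core} if all its vertices have valence at least three.
Let $\mathrm{G}_{k,\ell}$ be the chain complex spanned by cores with $\ell$ loops, oriented by $\det(\RR^{E(G)})\otimes\det(H^k)^{-1}$, modulo isomorphism.
A core has degree $|E(G)|-k\ell$, and the boundary is the sum of the contractions of the edges that are not self-edges.
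This is Kontsevich's graph complex for $\RR^k$, in the version that allows self-edges \cite{Willw}.

\begin{thm}\label{thm:cohomology}
For $\ell\geq2$ and every $d$, the space $H^j(\fg_\ell,\delta)$ is dual to $H_j(\mathrm{G}_{k,\ell})$.
In particular, $H^1(\fg_\ell,\delta)=0$ for $\ell\geq k+2$.
\end{thm}

The proof combines the standard removal of univalent and bivalent vertices \cite{Willw} with a computation of higher Hochschild homology in the manner of Pirashvili \cite{Pir}.
The same combination is used for hairy graphs in \cite{TW}.

\begin{proof}
Filter $\cO(Y^d)$ by the degree $p$ along the fibres of $\partial$.
The graded pieces are the free modules $\cO(B^d)\otimes\Sym^p(H^d)^*$.
It follows that $\fg_\ell$ is the full linear dual of a chain complex $\fc_\ell$, whose elements are finite combinations of coefficients.
This complex has an exhaustive increasing filtration indexed by $p\geq0$, with graded pieces
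\begin{equation}\label{eq:gr}
\bigoplus_\Gamma\Big(\Sym^p(H^d)^*\otimes\Sym^q(B^d)\otimes\ori(\Gamma)^{-1}\Big)_{\Aut\Gamma},\qquad q=p+d\ell .
\end{equation}
Here and below we extend scalars to $\CC$.

We first identify the boundary map.
The term $a\circ w_0$ of $\delta a$ is a sum over all edges that are not self-edges.
The term $w_0\circ a$ is a sum over \emph{leaves}, that is, edges with a univalent end.
For a leaf the two compositions \eqref{eq:comp} agree, and they cancel in the commutator.
So the boundary in \eqref{eq:gr} contracts each edge $e$ that is neither a self-edge nor a leaf.
It acts through the isomorphism $H(\Gamma)\cong H(\Gamma/e)$ and the map $B(\Gamma)\to B(\Gamma/e)$ that adds the values of $\lambda$ at the two ends of $e$.

The boundary preserves the number of leaves.
Let $h$ be the sum, over all leaves, of the operation that subdivides the leaf and puts $\lambda=0$ at the new vertex.
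Subdividing creates exactly one new contractible edge, and contracting that edge undoes the subdivision.
All other contractions anticommute with $h$.
So the anticommutator of $h$ with the boundary is multiplication by the number of leaves.
Graphs with leaves therefore span an acyclic summand, which we discard.

A graph with no leaves and $\ell\geq2$ is a subdivision of a unique core $G$.
Filter by $|E(G)|$, which takes finitely many values.
The associated graded boundary keeps the core fixed.
For a fixed core, let $G_{\mathbf j}$ be the subdivision with $j_e$ new vertices on each edge $e$.
That edge then has $j_e+1$ segments.
Contracting them gives face maps, and subdividing them gives degeneracies.
Thus $\mathbf j\mapsto B(G_{\mathbf j})$ is a multisimplicial vector space.
Before taking coinvariants for $\Aut G$, our complex is the total complex of $\Sym^q(B(G_{\mathbf j})^d)$, tensored with the fixed space $\Sym^p(H^d)^*\otimes\ori(G)^{-1}$.

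Regard $G$ as a one-dimensional simplicial set.
Its $j$-simplices are the vertices of $G_{(j,\ldots,j)}$.
So the diagonal of $B(G_{\mathbf j})$ is the space of reduced chains of $G$, whose homology is $H$, in degree one.
By the Eilenberg--Zilber and K\"unneth theorems, and since we are in characteristic zero, the homology of $\Sym^q(B(G_{\mathbf j})^d)$ is
\[
\textstyle\bigwedge^q(H^d),\quad\text{in degree }\sum_ej_e=q .
\]
Its elements are shuffle products of classes of degree one.
The identification is therefore compatible with automorphisms of $G$, and with the maps $G\to G/e$ for $e$ not a self-edge.

Now $\dim H^d=d\ell$, while $q=p+d\ell$.
So \eqref{eq:gr} is acyclic for every $p>0$.
For $p=0$, each core contributes the single line $\bigwedge^{d\ell}(H^d)$.
This line cancels $d$ of the $N$ copies of $\det H$ in the orientation, and it lies in degree $|E(G)|+d\ell-N\ell=|E(G)|-k\ell$.
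The next differential contracts an edge of the core.
Thus the first page of the spectral sequence consists of one row, and that row is $\mathrm{G}_{k,\ell}$.
This proves the first assertion.

If $k=0$, a core has degree $|E(G)|\geq\ell\geq2$, so $H_1=0$.

If $k=1$, the degree of a core is its number of vertices minus one.
A core with a self-edge is zero, because reversing that edge reverses the orientation of $H$.
So degree one is spanned by the graph with two vertices and $\ell+1$ parallel edges.
For $\ell\geq3$, consider the triangle whose sides have multiplicities $1$, $2$ and $\ell-1$.
It is a core, and every contraction other than that of the simple side creates a self-edge.
Its boundary is therefore the graph with $\ell+1$ parallel edges, up to sign.
Hence $H_1=0$.
\end{proof}

\begin{cor}\label{cor:rigid}
Let $a$ and $a'$ be solutions that agree through loop order $k$, and suppose that $a_{k+1}-a'_{k+1}$ is $\delta$-exact.
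Then $a$ and $a'$ are equivalent.
In particular, up to equivalence, the quadratic identities determine the anomaly on $\CC^d$ from its one-loop term, and the anomaly on $\CC^d\times\RR$ from its terms through two loops.
\end{cor}

\begin{proof}
Suppose that the solutions agree below loop order $\ell\geq k+1$.
The quadratic identities show that $a_\ell-a'_\ell$ is closed.
It equals $\delta g$ for some $g\in\fg^0_\ell$, by hypothesis if $\ell=k+1$ and by Theorem \ref{thm:cohomology} otherwise.
Then $\exp(\ad g)\,a$ agrees with $a'$ through loop order $\ell$.
The product of these successive transformations converges in $\exp(\fg^0)$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Corollary \ref{cor:approx}, $r$ is a coefficientwise limit of solutions $w^\mu$.
Each coefficient of $a\circ a$ is a polynomial in finitely many coefficients of $a$, so $r$ is a solution.
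If $k=1$, then $r_1=w_1=0$.

By Lemma \ref{lem:displace}, each $w^\mu_{k+1}-w_{k+1}$ vanishes on the cycles of the chain complex $\fc_{k+1}$, which is defined as above also when $k=0$.
A cycle is a finite combination of coefficients, so $r_{k+1}-w_{k+1}$ vanishes on cycles as well.
Since $\fg_{k+1}$ is the full dual of $\fc_{k+1}$, this difference is exact.
Corollary \ref{cor:rigid} gives $g\in\fg^0$ with $w=\exp(\ad g)\,r$.

The vector field $g(I)$ is divisible by $\hbar$.
Its time-one flow $F$ is therefore defined, invertible, and equal to the identity modulo $\hbar$.
By Lemma \ref{lem:action} we have $F(I)=I+\chi(I)$, where
\[
\chi=g+\tfrac1{2!}\,g\circ g+\tfrac1{3!}\,(g\circ g)\circ g+\cdots .
\]
By the same lemma, $F$ preserves the vector field $Q^{hol}$ and pulls $w$ back to $\exp(-\ad g)\,w=r$.
This is \eqref{eq:intertwine}.
Since $\dd F_I$ is invertible, the last assertion follows from Proposition \ref{prop:qme}.
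\end{proof}

\begin{thebibliography}{BGKWY}

\bibitem[AK]{AK} F.~Ardila and C.~Klivans, \emph{The Bergman complex of a matroid and phylogenetic trees}, J. Combin. Theory Ser. B \textbf{96} (2006).

\bibitem[BG]{BG} P.-H.~Balduf and D.~Gaiotto, \emph{Combinatorial proof of a non-renormalization theorem}, arXiv:2408.03192.

\bibitem[BK]{BK} D.~I.~Bernstein and R.~Krone, \emph{The tropical Cayley--Menger variety}, arXiv:1812.09370.

\bibitem[BGKWY]{BGKWY} K.~Budzik, D.~Gaiotto, J.~Kulp, J.~Wu and M.~Yu, \emph{Feynman diagrams in four-dimensional holomorphic theories and the Operatope}, arXiv:2207.14321.

\bibitem[Cla]{Cla} O.~Clarke, S.~Dewar, D.~Green Tripp, J.~Maxwell, A.~Nixon, Y.~Ren and B.~Smith, \emph{A tropical approach to rigidity: counting realisations of frameworks}, arXiv:2502.10255.

\bibitem[Cos]{Cos} K.~Costello, \emph{Renormalization and effective field theory}, Math. Surveys Monogr. \textbf{170}, Amer. Math. Soc., 2011.

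\bibitem[Edm]{Edm} J.~Edmonds, \emph{Minimum partition of a matroid into independent subsets}, J. Res. Nat. Bur. Standards \textbf{69B} (1965).

\bibitem[FGY]{FGY} L.~O.~Felder, Z.~Gui and C.~A.~S.~Young, \emph{Higher chiral algebras in a polysimplicial model}, arXiv:2506.09728.

\bibitem[FS]{FS} W.~Fulton and B.~Sturmfels, \emph{Intersection theory on toric varieties}, Topology \textbf{36} (1997).

\bibitem[GKW]{GKW} D.~Gaiotto, J.~Kulp and J.~Wu, \emph{Higher operations in perturbation theory}, arXiv:2403.13049.

\bibitem[GWW]{GWW} Z.~Gui, M.~Wang and B.~R.~Williams, \emph{Higher-dimensional chiral algebras in the Jouanolou model and free-field realization}, arXiv:2510.26608.

\bibitem[LLC]{LLC} B.~Li, K.~Liu and C.-M.~Chang, \emph{Holomorphic Feynman diagrams in four dimensions and the quantum BPS ring}, arXiv:2611.24160.

\bibitem[Li]{Li} S.~Li, \emph{Vertex algebras and quantum master equation}, arXiv:1612.01292.

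\bibitem[Pir]{Pir} T.~Pirashvili, \emph{Hodge decomposition for higher order Hochschild homology}, Ann. Sci. \'Ecole Norm. Sup. \textbf{33} (2000).

\bibitem[RST]{RST} J.~Richter-Gebert, B.~Sturmfels and T.~Theobald, \emph{First steps in tropical geometry}, Contemp. Math. \textbf{377} (2005).

\bibitem[Spe]{Spe} D.~Speyer, \emph{Tropical linear spaces}, SIAM J. Discrete Math. \textbf{22} (2008).

\bibitem[TW]{TW} V.~Turchin and T.~Willwacher, \emph{Commutative hairy graphs and representations of $\mathrm{Out}(F_r)$}, J. Topol. \textbf{10} (2017).

\bibitem[Wan]{Wang} M.~Wang, \emph{Feynman graph integrals on $\CC^d$}, arXiv:2401.08113.

\bibitem[WW]{WW} M.~Wang and B.~R.~Williams, \emph{On the renormalization and quantization of topological-holomorphic field theories}, arXiv:2407.08667.

\bibitem[WY]{WY} M.~Wang and J.~Yan, \emph{Renormalizations in holomorphic field theories on K\"ahler manifolds}, arXiv:2608.00546.

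\bibitem[Wil]{Wil} B.~R.~Williams, \emph{Renormalization for holomorphic field theories}, Comm. Math. Phys. \textbf{374} (2020).

\bibitem[Wlw]{Willw} T.~Willwacher, \emph{M.~Kontsevich's graph complex and the Grothendieck--Teichm\"uller Lie algebra}, Invent. Math. \textbf{200} (2015).

\end{thebibliography}

\end{document}
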